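\documentclass[10pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\cS}{\mathcal S}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Optimality of Matching Pursuit\\ in Continuous Wavelet Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Matching pursuit can be very slow in a general dictionary, and the known guarantees of fast convergence assume nearly orthogonal atoms. Continuous wavelet systems contain nearly parallel atoms. We prove that matching pursuit is nevertheless optimal in many of them. For Gaussian time-frequency atoms, every square integrable signal and every $\beta>0$, the error after $n$ steps is $O(n^{-\beta})$ if and only if the error of the best $n$-term approximation is $O(n^{-\beta})$. No separation of the atoms and no bound on the coefficients is assumed. The same holds for Cauchy wavelets, and for their shearlet analogues, of order at least $C(1+\beta)^2$. For all Schwartz windows in the time-frequency setting, and for narrow-band windows in geometric wavelet transforms, we characterize the signals on which the algorithm attains a given rate. The proofs rest on the fact that the quadratic form of every wavelet multiplier with a slowly varying symbol decreases at each step. We also show that the conclusions fail for some smooth wavelets, and for orthogonal matching pursuit.
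\end{abstract}

\textbf{Keywords.} Matching pursuit, continuous wavelet, wavelet multiplier, best $n$-term approximation, Lebesgue inequality

\section{Introduction}

This paper is about greedy sparse approximation by the atoms of a continuous wavelet system. Such a system is specified by a square integrable representation $\pi$ of a group $G$, the \emph{phase space}, in a Hilbert space $\cS$ of signals, and by a \emph{window} $f\in\cS$ of norm one. The \emph{atoms} are the vectors $\pi(g)f$, and the \emph{wavelet transform} is
\[ V[s](g)=V_f[s](g)=\ip{s}{\pi(g)f}. \]
The short time Fourier transform (STFT), the 1D wavelet transform and the shearlet transform are of this form. Let $\Sigma_n$ be the set of linear combinations of at most $n$ atoms, and let
\[ \sigma_n(s)=\inf_{h\in\Sigma_n}\norm{s-h},\qquad \sigma_0(s)=\norm s, \]
be the best $n$-term error. The positions and the coefficients in this infimum are unrestricted.

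Matching pursuit, introduced by Mallat and Zhang \cite{MZ} for time-frequency atoms, builds an $n$-term approximation one atom at a time. Fix $0<t\le1$. Starting from $r_0=s$, choose $g_n\in G$ and set
\begin{equation}\label{MP}
c_n=V[r_n](g_n),\qquad r_{n+1}=r_n-c_n\pi(g_n)f,\qquad\text{where}\quad |c_n|\ge t\norm{V[r_n]}_\infty .
\end{equation}
The original algorithm is the case $t=1$, and smaller values of $t$ allow an inexact search. Levie and Sochen \cite{LS} developed a wavelet-Plancherel theory for multipliers, and used it to search quickly for large coefficients in the continuous system. Their analysis concerns the cost of one step. It leaves open how many steps are needed. Clearly $\norm{r_n}\ge\sigma_n(s)$, and the question is whether $\norm{r_n}$ decays as fast as $\sigma_n(s)$.

For general dictionaries it does not. On signals with absolutely summable coefficients, the best rate is $n^{-1/2}$. The worst case exponent of matching pursuit is about $0.182$, by an upper bound of Sil'nichenko \cite{Sil} and a lower bound of Klusowski and Siegel \cite{KS} in which the signal is a combination of two atoms. Optimality holds only for slow rates \cite{Tem}. Orthogonal matching pursuit (OMP) attains $n^{-1/2}$ \cite{DT,BCDD}, and gains a further factor for compact dictionaries \cite{SX}. A second line of work assumes incoherence or a restricted isometry property \cite{Tropp,GV,Zhang}. The closest result to ours is due to Livshitz \cite{Liv}. He showed that matching pursuit is optimal on the classes with $\ell^p$ coefficients, $1\le p<2$, if the cumulative coherence is small, and that it can be slower than $n^{-1/2}$ if the cumulative coherence is merely finite. A continuous system has coherence $1$ and infinite cumulative coherence. We know of no earlier result that gives even the rate $n^{-1/2}$ for matching pursuit with all Gaussian time-frequency atoms.

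Our approach uses the multipliers $M_w=V^*wV$, where the symbol $w$ acts by multiplication on $L^2(G)$. By construction, matching pursuit decreases $\norm{r}^2=\ip{M_1r}{r}$. We show that it also decreases $\ip{M_wr}{r}$, simultaneously for all slowly varying symbols $w\ge0$. The algorithm therefore cannot spread the energy of the signal far in phase space, and this is enough for optimality. Weighted energies are a familiar tool for proving decay in elliptic equations \cite{Agmon}. Here it is the greedy selection rule that makes them monotone.

\subsection{Main contribution}
\begin{itemize}
\item For Gaussian time-frequency atoms in any dimension, matching pursuit attains every polynomial rate of best $n$-term approximation, for every signal (Theorem \ref{T:gauss}). The same holds for Cauchy wavelets and shearlets, up to a rate proportional to the square root of their order (Theorem \ref{T:cauchy}).
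\item For general square integrable representations, under a localization condition on the window, we characterize the signals with a given rate of convergence. Moreover, the coefficients $c_n$ have minimal $\ell^q$ quasi-norm up to a constant, for $q\le 1$ in a range determined by the window (Theorem \ref{T:main}). The condition holds for all Schwartz windows in the STFT, and for narrow-band windows in geometric wavelet transforms.
\item Smoothness and vanishing moments of a wavelet cannot replace the localization condition (Theorem \ref{T:slow}), and OMP cannot replace matching pursuit (Theorem \ref{T:omp}).
\end{itemize}

\subsection{Outline}
Section \ref{S:1D} presents the results for one-dimensional signals, with the proofs postponed. Section \ref{S:prelim} fixes the general setting. Section \ref{S:mult} proves the monotonicity of multipliers and the general convergence theorem. Section \ref{S:best} compares the algorithm with best $n$-term approximation, and Section \ref{S:ex} treats the specific transforms. The two negative results are proved in the appendix.

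\section{The one-dimensional theory}\label{S:1D}

Throughout the paper, the constants $C,c>0$ may depend on the window, on $t$ and on the exponents. They never depend on the signal, on $n$ and $m$, or on the choices made in (\ref{MP}).

\subsection{Time-frequency atoms}
Let $\cS=L^2(\RR)$, and take as atoms all translations and modulations of a Gaussian. For every $t\in(0,1]$, $\beta>0$ and $s\in\cS$, we prove that
\begin{equation}\label{rate}
\norm{r_n}\le C\,n^{-\beta}\max_{0\le m\le n}(m+1)^\beta\sigma_m(s),\qquad n\ge1 .
\end{equation}
In particular,
\[ \norm{r_n}=O(n^{-\beta})\quad\Longleftrightarrow\quad\sigma_n(s)=O(n^{-\beta}). \]
We also prove the Lebesgue-type inequality
\[ \norm{r_n}\le\sigma_m(s)+Ce^{-c(n/m)^{1/3}}\norm s . \]
Thus $O(m\log^3(1/\epsilon))$ greedy steps come within $\epsilon\norm s$ of the best $m$-term error.

For an arbitrary Schwartz window and $0<q<2$, the error is $O(n^{1/2-1/q})$ exactly when $V[s]$ is in weak $L^q$. On Schwartz signals the algorithm converges faster than any power of $n$.

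\subsection{Wavelet atoms}
Let $\cS=L^2(0,\infty)$ be the space of analytic signals, written in frequency. The Cauchy wavelet of order $\alpha$ is a multiple of $\xi^{(\alpha-1)/2}e^{-\xi}$. We prove that its translations and dilations satisfy (\ref{rate}) whenever $\alpha\ge C(1+\beta)^2/t^2$, with an absolute constant $C$. The weak $L^q$ characterization holds for smooth band-limited wavelets whose relative bandwidth is small enough, depending on $q$ and $t$.

\subsection{Limits of the theory}
The two cases differ because volumes grow polynomially in the time-frequency plane and exponentially in the affine group. In the affine group, the error made at one step can be passed to many places at a finer scale.

\begin{theorem}\label{T:slow}
For every $N\ge1$ there are a compactly supported real wavelet $f\in C^N(\RR)$ with $N$ vanishing moments, an exponent $0<\beta<1/2$, and a signal $s\in L^2(\RR)$ with the following properties. The signal is a finite linear combination of translations and positive dilations of $f$. Every run of (\ref{MP}) with these atoms and $t=1$ satisfies $\norm{r_n}\asymp n^{-\beta}$ and $\sum_n|c_n|=\infty$.
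\end{theorem}

In OMP, the point $g_n$ maximizes $|V[r_n]|$, and $r_{n+1}$ is $s$ minus its orthogonal projection upon the span of all atoms selected so far. Dereventsov \cite{Der} showed that, in abstract dictionaries, OMP can be slower than matching pursuit on individual signals. This already happens for the STFT.

\begin{theorem}\label{T:omp}
There are $f,s\in C_c^\infty(\RR)$ such that, with all translations and modulations of $f$ as atoms, every run of OMP has error exactly $(n+1)^{-1/2}$ after $n$ steps, while every run of matching pursuit has error $O(n^{-\beta})$ for all $\beta>0$.
\end{theorem}

\section{Preliminaries}\label{S:prelim}

\subsection{Continuous wavelet transforms}
Let $G$ be a second countable locally compact group, and let $\pi$ be a square integrable representation, possibly projective. A unit vector $f$ is a window if $V_f[f]\in L^2(G)$. By the orthogonality relations \cite{GMP}, $V=V_f$ is then a multiple of an isometry. We normalize the left Haar measure $\mu$ so that $V:\cS\to L^2(G)$ is an isometry. Functions in its range are continuous and vanish at infinity, so (\ref{MP}) is well defined also for $t=1$. We write $\norm\cdot_q$ for the quasi-norm of $L^q(G)$ or $\ell^q$, and $\norm F_{q,\infty}^q=\sup_{\lambda>0}\lambda^q\mu\{|F|>\lambda\}$.

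Let $K=|V[f]|$ be the modulus of the ambiguity function. Then $K\le1$, and
\begin{equation}\label{repro}
|V[\pi(g)f](y)|=K(g^{-1}y),\qquad |V[s](g)|\le\int_G|V[s](y)|\,K(g^{-1}y)\,d\mu(y).
\end{equation}
For a measurable symbol $w:G\to[0,1]$ we have $\ip{M_ws}{s}=\int_Gw\,|V[s]|^2d\mu$. Every run of (\ref{MP}) satisfies
\begin{equation}\label{energy}
\norm{r_n}^2-\norm{r_{n+1}}^2=|c_n|^2 .
\end{equation}

\subsection{Localized windows}
A \emph{weight} is a continuous function $v:G\to[1,\infty)$ with $v(gy)\le v(g)v(y)$ and $v(g^{-1})=v(g)$.

\begin{definition}
Let $0<p\le1$ and $0<t\le1$. The window $f$ is \emph{$(p,t)$-localized} if there is a weight $v$ such that
\[ \text{(L1)}\ \ v^{-p}\in L^1(G),\qquad \text{(L2)}\ \ Kv\in L^\infty(G),\qquad \text{(L3)}\ \ \int_GK\,(v^2-1)\,d\mu\le\frac t3 . \]
Given $v$, a measurable symbol $w:G\to[0,1]$ is \emph{slowly varying} if $w(y)\le v(g^{-1}y)^2w(g)$ for all $g,y\in G$.
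\end{definition}

Condition (L1) asks $v$ to outgrow the volume of phase space, while (L3) asks $v$ to be close to $1$ on the bulk of the ambiguity function. By (L1) and (L2), $K\in L^q(G)$ for all $q\ge p$. Hence
\begin{equation}\label{synth}
\Big\|V\Big[\sum_ja_j\pi(y_j)f\Big]\Big\|_q\le\norm K_q\norm a_q,\qquad p\le q\le1 .
\end{equation}

\section{Multipliers and the convergence of matching pursuit}\label{S:mult}

In this section $f$ is $(p,t)$-localized with weight $v$, and $r_n,c_n$ come from an arbitrary run of (\ref{MP}).

\subsection{Monotonicity of multipliers}

\begin{proposition}\label{P:mono}
For every slowly varying symbol $w$, the sequence $\ip{M_wr_n}{r_n}$ is non-increasing.
\end{proposition}

\begin{proof}
Put $\Delta=|V[r_{n+1}]|^2-|V[r_n]|^2$. By (\ref{energy}), $\int\Delta\,d\mu=-|c_n|^2$. The selection rule gives $|V[r_n]|\le|c_n|/t$ everywhere. So, by (\ref{repro}),
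\[ |\Delta(y)|\le\frac2t|c_n|^2K(g_n^{-1}y)+|c_n|^2K(g_n^{-1}y)^2\le\frac3t|c_n|^2K(g_n^{-1}y). \]
Since $w$ is slowly varying, $|w(y)-w(g_n)|\le w(g_n)\big(v(g_n^{-1}y)^2-1\big)$. Therefore
\[ \int w\Delta\,d\mu=-w(g_n)|c_n|^2+\int\big(w-w(g_n)\big)\Delta\,d\mu
\le w(g_n)|c_n|^2\Big(-1+\frac3t\int K(v^2-1)\,d\mu\Big). \]
The right-hand side is non-positive by (L3).
\end{proof}

Think of $w$ as a mask that is small on the important part of $V[s]$ and equal to $1$ far from it. The next statement says that matching pursuit competes with every such mask, without knowing any of them.

\begin{proposition}\label{P:mask}
Let $w$ be slowly varying, with $\mu\{w<1\}\le A$ and $0<A<\infty$. Then
\begin{align}
\norm{r_n}^2&\le\ip{M_ws}{s}+t^{-2}|c_n|^2\,\mu\{w<1\},\label{mask1}\\
\norm{r_n}^2&\le\ip{M_ws}{s}+e^{-t^2n/A}\norm s^2.\label{mask2}
\end{align}
\end{proposition}

\begin{proof}
Write $\norm{r_n}^2=\ip{M_wr_n}{r_n}+\int(1-w)|V[r_n]|^2d\mu$. Proposition \ref{P:mono} and the selection rule give (\ref{mask1}). The sequence $b_n=\norm{r_n}^2-\ip{M_ws}{s}$ is non-increasing, and $b_n-b_{n+1}=|c_n|^2\ge t^2b_n/A$. Hence $(b_{n+1})_+\le e^{-t^2/A}(b_n)_+$, which gives (\ref{mask2}).
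\end{proof}

\subsection{Symbols adapted to a signal}
We build symbols from the maximal function
\[ h^\sharp(g)=\sup_{y\in G}\frac{|V[h](y)|}{v(g^{-1}y)},\qquad h\in\cS . \]
It is lower semicontinuous, and satisfies $|V[h]|\le h^\sharp\le\norm h$ and $h^\sharp(y)\le v(g^{-1}y)h^\sharp(g)$. The next lemma is a version of Peetre's classical estimate \cite{Peetre}.

\begin{lemma}\label{L:max}
We have $\norm{h^\sharp}_q\le C\norm{V[h]}_q$ for $p\le q<\infty$, and $\norm{h^\sharp}_{q,\infty}\le C\norm{V[h]}_{q,\infty}$ for $p<q<\infty$.
\end{lemma}

\begin{proof}
By (\ref{repro}), (L2), and $v(g^{-1}y)\le v(g^{-1}x)v(x^{-1}y)$,
\[ \frac{|V[h](x)|}{v(g^{-1}x)}\le C\int\frac{|V[h](y)|}{v(g^{-1}y)}\,d\mu(y)\le C\,h^\sharp(g)^{1-p}\int\frac{|V[h](y)|^p}{v(g^{-1}y)^p}\,d\mu(y). \]
Taking the supremum in $x$ gives $h^\sharp(g)^p\le C\int|V[h](y)|^pv(g^{-1}y)^{-p}d\mu(y)$. The kernel $v(g^{-1}y)^{-p}$ is symmetric, and its integral in $y$ is a finite constant by (L1). It thus defines a bounded operator on $L^1$ and $L^\infty$. By interpolation, this operator is bounded on $L^{q/p}$, and on weak $L^{q/p}$ if $q>p$.
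\end{proof}

\subsection{The convergence theorem}

\begin{theorem}\label{T:main}
Let $f$ be $(p,t)$-localized, let $s\in\cS$, and let $p<q<2$.
\begin{enumerate}
\item For every $h\in\cS$ and $n\ge1$,
\begin{equation}\label{oracle}
\norm{r_n}\le2\norm{s-h}+Cn^{1/2-1/p}\norm{V[h]}_p .
\end{equation}
\item $\norm{r_n}=O(n^{1/2-1/q})$ if and only if $\norm{V[s]}_{q,\infty}<\infty$.
\item $\norm{(c_n)}_q\le C\norm{V[s]}_q$. If $q\le1$, then $\norm{(c_n)}_q\le C\norm a_q$ for every expansion $s=\sum_ja_j\pi(y_j)f$.
\end{enumerate}
\end{theorem}

The signals with $V[s]\in L^q$ form the coorbit spaces of \cite{FG,Rauhut}, which include modulation spaces and Besov spaces.

\begin{proof}
For $h\in\cS$ and $\lambda>0$, define
\[ w=\min\big\{1,(\lambda/h^\sharp)^{2-p}\big\},\qquad \Phi_h(\lambda)=\int\min\big\{(h^\sharp)^2,\lambda^{2-p}(h^\sharp)^p\big\}\,d\mu , \]
with $w=1$ if $h=0$. The symbol $w$ is slowly varying. Both $\ip{M_wh}{h}$ and $\lambda^2\mu\{w<1\}$ are at most $\Phi_h(\lambda)$. Hence $\ip{M_ws}{s}\le2\norm{s-h}^2+2\Phi_h(\lambda)$. If $r_n\ne0$, we use (\ref{mask1}) with $\lambda=|c_n|/t$, and get
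\begin{equation}\label{key}
\norm{r_n}^2\le2\norm{s-h}^2+3\,\Phi_h(|c_n|/t).
\end{equation}
With $\Phi_h(0)=0$, this also holds when $r_n=0$.

Suppose that $\Phi_h(\lambda)\le E^u\lambda^{2-u}$ for some $0<u<2$, some $E>0$ and all $\lambda$. Put $b_n=\norm{r_n}^2-2\norm{s-h}^2$ and $\theta=u/(2-u)$. While $b_n>0$, (\ref{energy}) and (\ref{key}) give $b_n-b_{n+1}\ge cE^{-2\theta}b_n^{1+\theta}$. If also $b_{n+1}>0$, convexity gives
\[ b_{n+1}^{-\theta}-b_n^{-\theta}\ge\theta b_n^{-\theta-1}(b_n-b_{n+1})\ge c\theta E^{-2\theta}. \]
Summing, we obtain
\begin{equation}\label{rec}
\norm{r_n}^2\le2\norm{s-h}^2+CE^2n^{1-2/u}.
\end{equation}

\emph{Part 1.} We have $\Phi_h(\lambda)\le\lambda^{2-p}\norm{h^\sharp}_p^p$. Use (\ref{rec}) with $u=p$, and Lemma \ref{L:max}.

\emph{Part 2.} Since $p<q<2$, integration of the distribution function gives $\Phi_s(\lambda)\le C\lambda^{2-q}\norm{s^\sharp}_{q,\infty}^q$. The ``if'' direction follows from Lemma \ref{L:max} and (\ref{rec}), with $h=s$ and $u=q$.

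Conversely, assume $\norm{r_n}=O(n^{1/2-1/q})$. By H\"older's inequality and (\ref{energy}),
\[ \sum_{2^j\le n<2^{j+1}}|c_n|^p\le2^{j(1-p/2)}\norm{r_{2^j}}^p=O(2^{j(1-p/q)}). \]
By (\ref{synth}), $\norm{V[s-r_{2^j}]}_p^p=O(2^{j(1-p/q)})$. Chebyshev's inequality, applied to $V[s-r_{2^j}]$ and to $V[r_{2^j}]$, gives
\[ \mu\{|V[s]|>2\lambda\}=O\big(\lambda^{-p}2^{j(1-p/q)}+\lambda^{-2}2^{j(1-2/q)}\big). \]
For $\lambda\le1$, the choice $2^j\asymp\lambda^{-q}$ makes this $O(\lambda^{-q})$. For $\lambda>1$ the measure is at most $\lambda^{-2}\norm s^2=O(\lambda^{-q})$.

\emph{Part 3.} Given $\tau>0$, let $n$ be the first index with $|c_n|\le\tau$. Since $\Phi_s$ is non-decreasing, (\ref{energy}) and (\ref{key}) give
\[ \sum_{j:\,|c_j|\le\tau}|c_j|^2\le\norm{r_n}^2\le3\,\Phi_s(\tau/t). \]
Multiply by $\tau^{q-3}$ and integrate over $\tau>0$. This yields
\[ \frac1{2-q}\sum_j|c_j|^q\le3t^{q-2}\Big(\frac1{q-p}+\frac1{2-q}\Big)\norm{s^\sharp}_q^q . \]
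Lemma \ref{L:max} gives the first claim, and (\ref{synth}) gives the second.
\end{proof}

\begin{remark}
For $t<1$, the search in (\ref{MP}) can be confined to a fixed grid. Indeed, $\norm{V[\pi(y)f-f]}_1<1-t$ for all $y$ in a compact neighborhood $W$ of the identity, and
\[ |\ip{r}{\pi(\gamma)(\pi(y)f-f)}|\le\norm{V[r]}_\infty\norm{V[\pi(y)f-f]}_1 . \]
So any set $\Gamma$ with $\Gamma W=G$ contains an admissible $g_n$, for every residual. The bisection search of \cite{LS} is not known to satisfy the selection rule, and our results apply to it only when it does.
\end{remark}

\section{Comparison with best $n$-term approximation}\label{S:best}

To use (\ref{oracle}) with a near-best $h\in\Sigma_m$, we need a bound on $\norm{V[h]}_p$ that does not involve the coefficients of $h$. Bounds of this kind are called Bernstein inequalities. For rational functions they are due to Peller and Pekarskii \cite{Peller,Pek}, and for Gaussians they can be derived from the Schatten class theory of Hankel forms \cite{JPR,Wall}. We give a short tensor product proof, which also provides a pointwise estimate needed later.

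\begin{definition}
Let $k\ge2$ be an integer. The window $f$ has a \emph{$k$-th root}, with bound $B$, if there is a continuous family of unit vectors $e_g$ in a Hilbert space $\mathcal H$ such that
\[ \ip{\pi(g)f}{\pi(y)f}=\ip{e_g}{e_y}^k,\qquad\int_G|\ip{u}{e_g}|^2d\mu(g)\le B\norm u^2\quad(u\in\mathcal H). \]
\end{definition}

\begin{lemma}\label{L:bern}
Suppose that $f$ has a $k$-th root, and let $h=\sum_{j=1}^ma_j\pi(y_j)f$. Let $P$ be the orthogonal projection upon the span of the $e_{y_j}$, and put $\rho(g)=\norm{Pe_g}^2$. There is a function $\Theta\ge0$ with
\[ |V[h]|^2\le\rho^{k-1}\Theta,\qquad\int\rho\,d\mu\le Bm,\qquad\int\Theta\,d\mu\le B\norm h^2 . \]
Consequently, $\norm{V[h]}_{2/k}\le B^{k/2}m^{(k-1)/2}\norm h$.
\end{lemma}

\begin{proof}
Expanding $\rho$ in an orthonormal basis of $P\mathcal H$ gives $\int\rho\,d\mu\le Bm$. The tensor $T=\sum_ja_je_{y_j}^{\otimes k}$ has norm $\norm h$, and
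\[ V[h](g)=\ip{T}{e_g^{\otimes k}}=\ip{T}{(Pe_g)^{\otimes(k-1)}\otimes e_g}. \]
Write $T=\sum_i\epsilon_i\otimes u_i$, where $\{\epsilon_i\}$ is an orthonormal basis of $(P\mathcal H)^{\otimes(k-1)}$. Then $\sum_i\norm{u_i}^2=\norm h^2$. By the Cauchy--Schwarz inequality, $\Theta(g)=\sum_i|\ip{u_i}{e_g}|^2$ has the required properties. The last claim is H\"older's inequality for $\rho^{(k-1)/k}\Theta^{1/k}$.
\end{proof}

\begin{proposition}\label{P:best}
If $f$ is $(2/k,t)$-localized and has a $k$-th root, then (\ref{rate}) holds for every $s\in\cS$ and every $0<\beta<(k-1)/2$.
\end{proposition}

\begin{proof}
Put $p=2/k$, so that $1/p-1/2=(k-1)/2$. Let $s\neq0$, let $E$ be the maximum in (\ref{rate}), and let $J$ be the largest integer with $2^J-1\le n$. For $0\le j\le J$, choose $h_j\in\Sigma_{2^j-1}$ with $\norm{s-h_j}\le2E2^{-j\beta}$ and $h_0=0$. Lemma \ref{L:bern} gives
\[ \norm{V[h_j-h_{j-1}]}_p\le CE\,2^{j((k-1)/2-\beta)} . \]
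Summing the $p$-th powers, we get $\norm{V[h_J]}_p\le CE\,n^{(k-1)/2-\beta}$. Now apply (\ref{oracle}) with $h=h_J$.
\end{proof}

\section{Examples of continuous wavelet transforms}\label{S:ex}

\subsection{The short time Fourier transform}
Let $\cS=L^2(\RR^d)$ and $G=\RR^{2d}$. For $z=(u,\omega)$, put $\pi(z)s(x)=e^{2\pi i\omega\cdot(x-u/2)}s(x-u)$. Here $\mu$ is the Lebesgue measure.

\begin{proposition}\label{P:stft}
Every Schwartz window is $(p,t)$-localized for all $p,t\in(0,1]$.
\end{proposition}

\begin{proof}
The function $K$ decays faster than any power. The weight $v(z)=(1+|z|/R)^N$, with $Np>2d$, satisfies (L1) and (L2). By dominated convergence, it satisfies (L3) for large $R$.
\end{proof}

\begin{theorem}\label{T:gauss}
Let $f(x)=2^{d/4}e^{-\pi|x|^2}$ and $0<t\le1$. For every $s\in L^2(\RR^d)$, inequality (\ref{rate}) holds for all $\beta>0$. Moreover, for all $m,n\ge1$,
\begin{equation}\label{leb}
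\norm{r_n}\le\sigma_m(s)+C\exp\big(-c\,(n/m)^{1/(2d+1)}\big)\norm s .
\end{equation}
\end{theorem}

\begin{proof}
We have $\ip{\pi(z)f}{\pi(z')f}=\exp\big(-\frac\pi2|z-z'|^2+i[z,z']\big)$, where $[\cdot,\cdot]$ is a real bilinear form. So, for each $k$, the family $e_z=\pi(z/\sqrt k)f$ is a $k$-th root with $B=k^d$. Propositions \ref{P:best} and \ref{P:stft} give (\ref{rate}).

For (\ref{leb}) we may assume $n>m$. Use the weight $v(z)=e^{\epsilon|z|}$, with $\epsilon>0$ so small that (L3) holds. Let $h\in\Sigma_m$. Replacing $h$ by the projection of $s$ upon the span of its atoms, we may assume $\norm h\le\norm s$. Fix $k\ge2$, take $\rho$ from Lemma \ref{L:bern}, and put $\Omega=\{\rho>1/4\}$. In the rest of the proof, the constants are independent of $k$.

Up to a unimodular factor, $e_z$ and $e_{z'}$ differ in norm by at most $\sqrt{\pi/k}\,|z-z'|$. Hence $\rho\ge1/16$ on the ball of radius $\sqrt k/8$ about each point of $\Omega$. Since $\int\rho\le k^dm$, a maximal $\sqrt k/4$-separated subset of $\Omega$ has at most $Cm$ points. Thus $\Omega$ is covered by $Cm$ balls of radius $\sqrt k/4$. The symbol
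\[ w(z)=\min\big\{1,\ 4^{-k}e^{2\epsilon\dist(z,\Omega)}\big\} \]
is slowly varying, and $\mu\{w<1\}\le Cmk^{2d}$. Integrating separately over $\Omega$ and over its complement, we get
\[ \ip{M_wh}{h}\le4^{-k}\norm h^2+4^{1-k}k^d\norm h^2\le C2^{-k}\norm s^2 . \]
Since $\ip{M_ws}{s}^{1/2}\le\norm{s-h}+\ip{M_wh}{h}^{1/2}$, inequality (\ref{mask2}) gives
\[ \norm{r_n}\le\norm{s-h}+C2^{-k/2}\norm s+e^{-cn/(mk^{2d})}\norm s . \]
Choose $k=\lceil(n/m)^{1/(2d+1)}\rceil$, and take the infimum over $h$.
\end{proof}

\begin{remark}
Proposition \ref{P:mono} uses only two properties of the subtracted unit vector $\varphi_n$. These are $|\ip{r_n}{\varphi_n}|\ge t\norm{V[r_n]}_\infty$, and $|V[\varphi_n](y)|\le K^*(g_n^{-1}y)$ for a fixed envelope $K^*\le1$ satisfying (L3). Hence Theorem \ref{T:main} also covers time-frequency dictionaries with finitely many Schwartz windows, or with Gaussians whose widths range over a compact subset of $(0,\infty)$. An unbounded range of widths is not covered.
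\end{remark}

\subsection{Geometric wavelet transforms}
Let $H\subset GL(d,\RR)$ be a closed subgroup. Suppose that, for some row vector $\xi_0$, the map $D\mapsto\xi_0D$ is a diffeomorphism of $H$ onto an open set $U\subset\RR^d$. The group $G=\RR^d\rtimes H$ acts on the frequency space $\cS=L^2(U)$ by
\[ \pi(x,D)s(\xi)=|\det D|^{1/2}e^{-i\xi\cdot x}s(\xi D). \]
This representation is square integrable \cite{BT}. In terms of a left Haar measure $dD$ of $H$, we have
\[ d\mu=\frac{dx\,dD}{c_f|\det D|},\qquad c_f=(2\pi)^d\int_H|f(\xi_0D)|^2dD . \]
The 1D wavelet, rotation-dilation wavelet and shearlet transforms are special cases.

\begin{proposition}
Let $\varphi\in C_c^\infty(\RR^d)$ have norm one, and let $p,t\in(0,1]$. The window $f(\xi)=\delta^{-d/2}\varphi((\xi-\xi_0)/\delta)$ is $(p,t)$-localized for all sufficiently small $\delta>0$.
\end{proposition}

\begin{proof}
Identify $(x,D)$ with the matrix $\big(\begin{smallmatrix}D&x\\0&1\end{smallmatrix}\big)$. In the operator norm, $\nu(g)=\max\{\norm g,\norm{g^{-1}}\}$ is a weight. A maximal $1/(2R)$-separated subset $\{g_i\}$ of $\{\nu\le R\}$ has $O(R^{2(d+1)^2})$ points. The translates by the $g_i$ of the compact set $\{y\in G:\norm{y-I}\le1/2\}$ cover $\{\nu\le R\}$. So $\nu^{-Np}\in L^1(G)$ if $Np>2(d+1)^2$. Fix such an integer $N$. Since $(x,D)\mapsto(\delta^2x,D)$ is an automorphism of $G$, the function $v(x,D)=\nu(\delta^2x,D)^N$ is a weight that satisfies (L1).

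In what follows, the constants are independent of small $\delta$. The image of $dD$ in $U$ has a continuous positive density, so $c_f\asymp1$. A change of variable gives
\[ K(x,D)=|\det D|^{1/2}\Big|\int\varphi(\eta)\,\overline{\varphi\big(\eta D+(\xi_0D-\xi_0)/\delta\big)}\,e^{i\delta\eta\cdot x}d\eta\Big| . \]
This vanishes unless $D=D_1^{-1}D_2$, with $\xi_0D_1$ and $\xi_0D_2$ in the support of $f$. Such $D$ satisfy $\norm{D-I}\le C\delta$, and lie in a set of measure $O(\delta^d)$. For these $D$, integration by parts gives $K\le C_L(1+\delta|x|)^{-L}$ for every $L$. Also $\nu(\delta^2x,D)\le1+C\delta(1+\delta|x|)$, so that
\[ v^2-1\le C\delta(1+\delta|x|)^{2N}. \]
Taking $L>2N+d$ proves (L2), and shows that the integral in (L3) is $O(\delta)$.
\end{proof}

\subsection{Cauchy wavelets and shearlets}
Write $\xi=(\xi_1,\xi')\in U=(0,\infty)\times\RR^{d-1}$. Let $H$ consist of the maps $\xi\mapsto(a\xi_1,\sqrt a(\xi'+\xi_1b))$, with $a>0$ and $b\in\RR^{d-1}$. This gives the 1D wavelet transform for $d=1$, and the shearlet transform for $d\ge2$. Let $f_\alpha$ be the unit vector proportional to
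\[ \xi_1^{\alpha/2-(d+1)/4}\exp\Big(-\xi_1-\frac{|\xi'|^2}{4\xi_1}\Big). \]

\begin{theorem}\label{T:cauchy}
There is a constant $C_d$, depending only on $d$, with the following properties.
\begin{enumerate}
\item If $\alpha\ge C_d(pt)^{-2}$, then $f_\alpha$ is $(p,t)$-localized.
\item If $\alpha\ge C_d(1+\beta)^2t^{-2}$, then (\ref{rate}) holds for the window $f_\alpha$ and every $s\in\cS$.
\end{enumerate}
\end{theorem}

\begin{proof}
To $g=(x,b,a)$ assign the point
\[ z'=b/2+ix',\qquad z_1=a+|b|^2/4+ix_1-z'\cdot z'/2, \]
where the dot product is bilinear. Then $2\operatorname{Re}z_1-|z'|^2=2a$. Integrating first in $\xi'$ and then in $\xi_1$, we find
\begin{equation}\label{kernel}
\ip{\pi(g)f_\alpha}{\pi(\tilde g)f_\alpha}=\Big(\frac{2\sqrt{a\tilde a}}{Z}\Big)^\alpha,\qquad Z=z_1+\overline{\tilde z_1}-z'\cdot\overline{\tilde z'},\quad\operatorname{Re}Z>0 .
\end{equation}
The Cayley transform $\zeta(g)=(z_1-1,\sqrt2z')/(z_1+1)$ maps $G$ diffeomorphically onto the unit ball of $\CC^d$, and maps the identity to $0$. It satisfies
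\[ \frac{4a\tilde a}{|Z|^2}=\frac{(1-|\zeta|^2)(1-|\tilde\zeta|^2)}{|1-\ip{\zeta}{\tilde\zeta}|^2}=\cosh^{-2}\dist(\zeta,\tilde\zeta). \]
Here $\dist$ is the Bergman distance, normalized by $\tanh\dist(0,\zeta)=|\zeta|$ \cite[Chapter 1]{Zhu}. By (\ref{kernel}), left translations of $G$ preserve this distance. Therefore $\ell(g)=\dist(0,\zeta(g))$ is symmetric and subadditive, and $K=\cosh^{-\alpha}\ell$. Moreover, the Haar measure is a multiple of the invariant volume of the ball, whose radial part is $\sinh^{2d-1}\ell\,\cosh\ell\,d\ell$. Put
\[ I(\gamma)=\int_0^\infty\cosh^{1-2\gamma}\ell\,\sinh^{2d-1}\ell\,d\ell=\frac{\Gamma(d)\Gamma(\gamma-d)}{2\Gamma(\gamma)},\qquad\gamma>d . \]
Thus $f_\alpha$ is a window when $\alpha>d$, and $I(\gamma)\asymp\gamma^{-d}$ for $\gamma\ge2d$.

Take $v=e^{3d\ell/p}$, which satisfies (L1), and put $\kappa=6d/p$. Assume $\alpha\ge\max\{25d,\kappa^2\}$, so that (L2) holds. By convexity and the inequality $\ln\cosh\ell\ge\frac25\min\{\ell,\ell^2\}$,
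\[ e^{\kappa\ell}-1\le\frac\kappa{\sqrt\alpha}\,e^{\sqrt\alpha\,\ell}\le\frac{4\kappa}{\sqrt\alpha}\cosh^{\alpha/2}\ell . \]
The measure $\mu$ is normalized by $\int K^2d\mu=1$. Hence
\[ \int K(v^2-1)\,d\mu\le\frac{4\kappa}{\sqrt\alpha}\,\frac{I(\alpha/4)}{I(\alpha)}\le\frac{C'_d}{p\sqrt\alpha}, \]
which proves Part 1.

For Part 2, let $k=\lfloor2\beta\rfloor+2$. If $C_d$ is large enough, then $f_\alpha$ is $(2/k,t)$-localized and $\alpha/k>d$. By (\ref{kernel}) and the orthogonality relations, $e_g=\pi(g)f_{\alpha/k}$ is a $k$-th root. Proposition \ref{P:best} applies.
\end{proof}

\appendix

\section{Proofs of the negative results}

\subsection{Proof of Theorem \ref{T:slow}}

We construct a signal that one greedy step turns into $m$ small copies of itself. Elements of $G$ are written as maps $g(y)=x+ay$ with $a>0$, and $\pi(g)\eta=a^{-1/2}\eta\circ g^{-1}$.

\paragraph{The construction.}
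Let $\eta$ be the $N$-th derivative of the cardinal B-spline of order $2N+2$, rescaled to have support $[0,1]$ and norm one. It is a $C^N$ spline of degree $N+1$, with rational knots and exactly $N$ vanishing moments. We first choose a large even integer $m$, and then a small rational $\lambda>0$. The constants in $O(\lambda^{1/4})$ may depend on $\eta$ and $m$.

Let $A\cup B$ be an alphabet with $|A|=|B|=m/2$. Place rational points $x_i$ with spacing $2/m$, in $[10,11]$ for $i\in A$ and in $[100,101]$ for $i\in B$. Put $\gamma_i(y)=x_i+\lambda y$ and $J=[0,102]$. For a word $u=i_1\cdots i_j$, put $\gamma_u=\gamma_{i_1}\circ\cdots\circ\gamma_{i_j}$ and $\eta_u=\pi(\gamma_u)\eta$. For small $\lambda$ we have $\gamma_iJ\subset J\setminus[0,1]$, and the intervals $\gamma_uJ$ with $|u|=j$ are at mutual distance at least $\lambda^{j-1}/m$. In particular, the $\eta_u$ have disjoint supports.

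Let $T_A=\sum_{i\in A}\pi(\gamma_i)$, define $T_B$ similarly, and put $T=T_A+T_B$ and $\rho=1.1/m$. Define
\begin{align*}
s&=\eta+bT\eta+b\rho\,T_BT_A\eta,\\
\psi=s-\rho Ts&=\eta+(b-\rho)T\eta-b\rho\,(T^2-T_BT_A)\eta-b\rho^2\,TT_BT_A\eta,
\end{align*}
and $f=\psi/\norm\psi$. We choose $b$ so that $\ip{\psi}{Ts}=0$, that is,
\[ b-\rho=b^2\rho\big(\tfrac34m+\tfrac14\rho^2m^2\big). \]
For large $m$, the intermediate value theorem gives a solution $b\in(\rho,2\rho)$, independent of $\lambda$. Then $b=\rho+O(m^{-2})$, and
\begin{equation}\label{b}
\norm\psi^2=\ip s\psi=1+mb(b-\rho)>1,\qquad b(b-\rho)\ge\tfrac34mb^3\rho .
\end{equation}
Let $L_i$ be the sum of the absolute values of the coefficients of $\psi$ on words of length $i$. Then $L_0=1$. As $m\to\infty$, we have $L_1\to0$, $L_2\to\frac34(1.1)^2$ and $L_3\to\frac14(1.1)^3$. So $L_1,L_2,L_3\le0.91$ for large $m$.

\paragraph{Step 1: only one scale contributes.}
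Say that $g$ has \emph{level} $j\in\ZZ$ if $\lambda^{j+1/2}<a\le\lambda^{j-1/2}$. For such $g$, and any finite sum with $|\alpha_u|\le1$,
\begin{equation}\label{level}
\Big\langle\sum_u\alpha_u\eta_u,\pi(g)\eta\Big\rangle=\alpha_{u_0}\ip{\eta_{u_0}}{\pi(g)\eta}+O(\lambda^{1/4})
\end{equation}
for some word $u_0$ of length $j$. The main term is absent if $j<0$. Indeed, $g[0,1]$ meets the supports of at most $m^{(i-j)_+}$ functions $\eta_u$ with $|u|=i$. For $i\ne j$, each of these contributes at most $\norm\eta_\infty\lambda^{|i-j|/2-1/4}$. Summing over $i\ne j$ gives (\ref{level}).

\paragraph{Step 2: approximate location of the maximum.}
For a non-empty set $\mathcal U$ of words of length $k$, consider the signal
\begin{equation}\label{state}
r=\sum_{u\in\mathcal U}\pi(\gamma_u)s+\rho\sum_{|u|=k,\ u\notin\mathcal U}\pi(\gamma_u)Ts .
\end{equation}
In Steps 2 and 3 we show that $F(g)=|\ip{r}{\pi(g)\psi}|$ is maximal exactly at the points $\gamma_u$ with $u\in\mathcal U$. Its value there is $\ip s\psi>1$.

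Write $r=\sum\alpha_u\eta_u$. Then $\alpha_u=1$ on $\mathcal U$, and $|\alpha_u|\le b$ elsewhere. Let $g$ have level $j$. Apply (\ref{level}) to each term of $\pi(g)\psi$, with $\lambda$ so small that the total error is at most $b$. If $j\ne k$, we get $F(g)\le0.91+5b<1$. If $j=k$, we get $F(g)\le|\alpha_u\ip{\eta_u}{\pi(g)\eta}|+4b$ for some word $u$ of length $k$.

Thus, if $F(g)\ge1$, there is $u\in\mathcal U$ such that $g'=\gamma_u^{-1}g$ satisfies $|\ip{\eta}{\pi(g')\eta}|\ge1-4b$. The function $|\ip{\eta}{\pi(\cdot)\eta}|$ is continuous, vanishes at infinity, and equals $1$ only at the identity. So, for large $m$, the map $g'$ moves the points of $J$ by at most $1$. Then $\pi(g)\psi$ meets only the term $\pi(\gamma_u)s$ of (\ref{state}), and $F(g)=|\ip{s}{\pi(g')\psi}|$.

\paragraph{Step 3: exact location of the maximum.}
Write $s=\eta+\sum_i\pi(\gamma_i)s_i$ and $\psi=\eta+\sum_i\pi(\gamma_i)\psi_i$, where
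\begin{align*}
s_i&=b\eta,&\psi_i&=(b-\rho)\eta-b\rho\,T\eta-b\rho^2T_BT_A\eta&&(i\in A),\\
s_i&=b\eta+b\rho\,T_A\eta,&\psi_i&=(b-\rho)\eta-b\rho\,T_B\eta-b\rho^2T_BT_A\eta&&(i\in B).
\end{align*}
The interval $g'[0,1]$ meets none of the $\gamma_iJ$. Each $g'\gamma_iJ$ misses $[0,1]$ and meets at most one $\gamma_{i'}J$, where $i'$ is in the same half of the alphabet as $i$. Hence $\ip{s}{\pi(g')\psi}$ equals $\ip{\eta}{\pi(g')\eta}$ plus at most $m$ terms $\ip{s_{i'}}{\pi(g_i)\psi_i}$, with $g_i=\gamma_{i'}^{-1}g'\gamma_i$. The dilation factor of $g_i$ is that of $g'$, and is within $2/102$ of $1$. We claim that each of these terms has modulus at most $b(b-\rho)$.

Suppose that $g_i[0,1]$ meets $[0,1]$. Then $g_i$ moves the points of $J$ by less than $4$, so it cannot mix the three intervals $[0,1]$, $[10,12]$ and $[100,102]$. Only the first of these meets the supports of both $s_{i'}$ and $\psi_i$. The term is therefore $b(b-\rho)\ip{\eta}{\pi(g_i)\eta}$.

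Otherwise $\ip{\eta}{\pi(g_i)\eta}=0$. By (\ref{level}), only pairs of words of length one contribute, up to $O(\lambda^{1/4})$. There are no such pairs for $i\in A$, and at most $m/2$ for $i\in B$. The term is at most $\frac12mb^2\rho^2+O(\lambda^{1/4})$. For small $\lambda$, this is less than $b(b-\rho)$ by (\ref{b}).

This proves the claim. We conclude that $F(g)\le|\ip{\eta}{\pi(g')\eta}|+mb(b-\rho)\le\ip s\psi$, with equality only if $g'$ is the identity.

\paragraph{Step 4: the rate.}
By (\ref{b}), the greedy step at $\gamma_u$ replaces $\pi(\gamma_u)s$ by $\pi(\gamma_u)(s-\psi)=\rho\,\pi(\gamma_u)Ts$. That is, it removes $u$ from $\mathcal U$. By induction, every run has residual $\rho^kT^ks$ after $1+m+\dots+m^{k-1}$ steps. The norm of this residual is
\[ (\rho\sqrt m)^k\norm s=m^{-\beta k}\norm s,\qquad\beta=\frac12-\frac{\ln1.1}{\ln m}. \]
Since $\norm{r_n}$ is monotone, $\norm{r_n}\asymp n^{-\beta}$. The next $m^k$ coefficients all equal $\rho^k\norm\psi$, and $m\rho>1$. Hence $\sum|c_n|=\infty$.

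\paragraph{Step 5: the signal is a finite sum of atoms.}
Both $s$ and $\psi$ are $C^N$ splines of degree $N+1$, with non-negative knots in $Q^{-1}\ZZ$ for some integer $Q$. So there are polynomials $P$ and $R$ with
\[ \hat\psi(\xi)=\xi^{-N-2}P(e^{-i\xi/Q}),\qquad\hat s(\xi)=\xi^{-N-2}R(e^{-i\xi/Q}). \]
The signal $s$ has at least $N$ vanishing moments. For small $\lambda$, the function $\psi$ has exactly $N$, since $\int y^N\eta_u=\lambda^{|u|(N+1/2)}\int y^N\eta$. Thus $P$ vanishes at $1$ to order exactly $2N+2$, and $R$ vanishes there to at least this order.

Let $D=\deg P$, $L=D!$ and $z=e^{-i\xi/(QL)}$. For integers $j\ge1$ and $l$, the atom with dilation $j/L$ and translation $l/(QL)$ has Fourier transform proportional to $\xi^{-N-2}z^lP(z^j)$. It therefore suffices to show that $R(z^L)$ lies in the ideal of $\CC[z,z^{-1}]$ generated by $P(z),P(z^2),\dots,P(z^{D+1})$. This ideal is generated by their greatest common divisor.

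Let $z_0\ne0$ be a common zero. Two of the roots $z_0,\dots,z_0^{D+1}$ of $P$ coincide, so $z_0^j=1$ for some $1\le j\le D$. Then $P(z^j)$ vanishes at $z_0$ to order exactly $2N+2$. Since $z_0^L=1$, the polynomial $R(z^L)$ vanishes there to at least this order. So the greatest common divisor divides $R(z^L)$. \qed

\subsection{Proof of Theorem \ref{T:omp}}

For large $N$, there are points $x_1,\dots,x_N\in[0,10]$ with the following two properties.
\begin{enumerate}
\item[(i)] The number $0$ and the differences $x_i-x_{i'}$, $i\ne i'$, are at mutual distance greater than $2N^{-6}$ modulo $1$.
\item[(ii)] The sum $S(\omega)=N^{-1}\sum_je^{-2\pi i\omega x_j}$ satisfies $|S(\omega)|\,|1-e^{-2\pi i\omega}|\le1/2$ for $|\omega|\le N^7$.
\end{enumerate}
To see this, choose the points independently and uniformly. A non-trivial integer combination of them is uniformly distributed modulo $1$, so (i) fails with probability $O(N^{-2})$. Next, $|\mathbb ES(\omega)|\,|1-e^{-2\pi i\omega}|\le1/5$, and $S-\mathbb ES$ is $40\pi$-Lipschitz. Hoeffding's inequality on a grid of spacing $10^{-4}$ gives $|S-\mathbb ES|\le1/10$ on $[-N^7,N^7]$, except with probability $O(N^7e^{-cN})$. This implies (ii).

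Fix $\theta\in C_c^\infty(0,1)$ of norm one, and put $\theta_N(x)=N^3\theta(N^6x)$. Let $T$ now denote translation by $1$, and define
\[ s=N^{-1/2}\sum_{i=1}^N\theta_N(\cdot-x_i),\qquad f=(s-Ts)/\sqrt2 . \]
By (i), the bumps $\theta_N(\cdot-x_i-j)$, $j\in\ZZ$, have disjoint supports. So the $T^js$ are orthonormal, and $\norm f=1$. For a finite non-empty interval of integers $J$, put $s_J=\sum_{j\in J}T^js$. We claim that
\[ F(u,\omega)=\sqrt2\,|V_f[s_J](u,\omega)| \]
has maximum $1$, attained exactly when $\omega=0$ and $u\in\{\min J-1,\max J\}$.

If $u$ is not within $N^{-6}$ of an integer, then by (i) at most two bumps of $\pi(u,\omega)f$ meet bumps of $s_J$, and $F\le2/N$. If $u=l+u'$, with $l\in\ZZ$ and $|u'|\le N^{-6}$, then only bumps with the same index $i$ meet, and
\[ F(u,\omega)=|V_\theta[\theta](N^6u',N^{-6}\omega)|\;|S(\omega)|\;\big|\chi_J(l)-e^{-2\pi i\omega}\chi_J(l+1)\big| . \]
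If exactly one of $l$ and $l+1$ is in $J$, this is at most $1$, with equality exactly when $u'=\omega=0$. If both are in $J$, it is at most $1/2$ for $|\omega|\le N^7$ by (ii), and $O(1/N)$ for $|\omega|>N^7$ by the decay of $V_\theta[\theta]$. If neither is in $J$, it vanishes. This proves the claim.

Suppose that after $n$ steps, OMP has selected the atoms $T^lf$ with $l,l+1\in J$, where $0\in J$ and $|J|=n+1$. This holds for $n=0$. The selected atoms span the combinations of $\{T^js\}_{j\in J}$ whose coefficients sum to zero. So the residual is $s_J/(n+1)$, and its norm is $(n+1)^{-1/2}$. By the claim, the next step extends $J$ by one point. This completes the induction.

Finally, $V_f[s]$ is a Schwartz function. By Proposition \ref{P:stft} and Theorem \ref{T:main}, the error of matching pursuit is $O(n^{-\beta})$ for every $\beta>0$. \qed

\end{document}
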